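\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\roi}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\wH}{\widetilde{H}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
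\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{SS}

\begin{document}

\title{Non-cuspidal Bianchi modular forms and big Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an imaginary quadratic field $K$ and an odd prime $p$ unramified in $K$. We prove that generic mod $p$ Hecke eigenspaces in the completed cohomology of $\GL_2$ over $K$, Eisenstein or not, have Gelfand--Kirillov dimension at most two. This gives the lower bound for the dimension of the big Hecke algebra predicted by Calegari and Emerton.

At regular Eisenstein ideals we deduce a big $R=\T$ theorem. In particular, given a non-cuspidal base change Bianchi modular form of positive weight, for all but finitely many $p$ every $p$-adic Galois representation congruent to it, and unramified outside $p$ and the level, occurs in completed cohomology.
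\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$. One of the main purposes of $p$-adic modular forms is to parametrize two-dimensional Galois representations, geometric or not: the big Hecke algebra $\T$ is expected to be a universal deformation ring $R$.

Over $\Q$, Gouv\^ea and Mazur \cite{GM} and B\"ockle \cite{Bo} proved theorems of this kind using the abundance of classical points. The residually reducible case was studied by Skinner and Wiles \cite{SW} for ordinary representations, and by Pan \cite{Pan} and Deo \cite{Deo} without this restriction.

Over an imaginary quadratic field $K$, cusp forms exist only in parallel weight, and the arguments based on classical points break down. Calegari and Emerton \cite{CE} predict that $\T$ has Krull dimension $6$. Gee and Newton \cite{GN} related this prediction to the Gelfand--Kirillov dimension of mod $p$ Hecke eigenspaces. They obtained $R=\T$ at non-Eisenstein ideals for $p$ split, assuming Taylor--Wiles hypotheses and a local-global compatibility conjecture. Non-cuspidal Bianchi modular forms give Eisenstein ideals, so they lie outside this theory. Their $p$-adic $L$-functions are studied by Palacios in \cite{Pal}, and Berger and Klosin \cite{BK} proved an $R=\T$ theorem at Eisenstein ideals for ordinary deformations of fixed weight.

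In this article we bound the Gelfand--Kirillov dimension at Eisenstein and non-Eisenstein ideals alike, for $p$ split or inert, with no condition on the Galois representation at $p$. We then determine $\T$ along the families of non-cuspidal forms.

\subsection{Hecke eigenspaces modulo \texorpdfstring{$p$}{p}}

Suppose $p$ is unramified in $K$, and let $Y_n$ be the Bianchi manifold of full level $Np^n$. In Section \ref{S2} we recall the completed cohomology of this tower. A maximal ideal $\gm$ of the Hecke algebra, with residue field $\F$ of characteristic $p$, is \textit{generic} if, for some auxiliary prime $\ell$ split in $K$, the Hecke polynomials at the two primes above $\ell$ do not have roots in the ratio $\ell$. In Section \ref{S4} we obtain the following (see Theorem \ref{GK}):

\begin{theorem}\label{A}
If $\gm$ is generic, then
\[
\dim_{\F}H^1(Y_n,\F)[\gm]=O(p^{2n}),\qquad \dim_{\F}H_c^1(Y_n,\F)[\gm]=O(p^{2n}).
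\]
\end{theorem}

The exponent $2$ is that of a principal series and cannot be lowered. For comparison, a connected component of $Y_n$ has volume of order $p^{6n}$.

The proof takes place on the unitary group $\mathrm{U}(2,2)$. At a generic ideal its completed homology lies in a single degree, has no $p$-torsion, and is detected by cusp forms. Sen theory therefore describes the action of the centre of the enveloping algebra. In Section \ref{S3} we turn this statement in characteristic zero into a bound for the singular support of the mod $p$ eigenspace. That bound is preserved by Poincar\'e duality and by passage to subquotients, so it reaches the torsion classes in the boundary, where Bianchi manifolds appear.

Several ideas here come from earlier work. The use of the boundary follows Scholze \cite{Sch} and \cite{ACC}. Dospinescu, Pa\v{s}k\=unas and Schraen related infinitesimal characters to Sen theory \cite{DPS1} and to Gelfand--Kirillov dimension \cite{DPS2}. Ivan\v{c}i\'c and McDonald \cite{IM} transferred infinitesimal characters from $\mathrm{U}(n,n)$ to $\GL_n$ at non-Eisenstein ideals, and Sorgdrager \cite{So} used symbols of Casimir elements to obtain the optimal dimension bound for $\GL_2$. We prove the versions of these last two steps that we need.

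\subsection{Non-cuspidal forms and pro-modularity}

Let $\T$ be the big Hecke algebra at a generic ideal $\gm$. Let $R$ be the universal deformation ring of the corresponding pseudorepresentation of $G_{K,S}$, where $S$ is the set of primes dividing $Np$. By \cite{Sch}, $R$ surjects onto $\T^{\mathrm{red}}$. We call a point of $\Spec R$ \textit{pro-modular} if it lies in $\Spec\T$.

When $\gm$ is Eisenstein, sums of two characters form a closed subset of $\Spec R$ of dimension $5$. It contains the points attached to non-cuspidal forms, and we call its irreducible components the \textit{Eisenstein families}. In Section \ref{S5} we prove (see Theorems \ref{dimension} and \ref{families} for the precise statements):

\begin{theorem}\label{B}
Every irreducible component of $\Spec\T$ has dimension at least $6$. If $\gm$ is attached to two distinct characters of conductor dividing $Np$, then each Eisenstein family lies on exactly one irreducible component of $\Spec R$. This component has dimension $6$ and all its points are pro-modular.
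\end{theorem}

We call the ideal attached to $\overline\chi_1\oplus\overline\chi_2$ \textit{regular} if $\overline\chi=\overline\chi_1/\overline\chi_2$ is non-trivial and $H^2(G_{K,S},-)$ vanishes on $\F$, $\overline\chi$ and $\overline\chi^{-1}$. In this case the description is complete up to nilpotents (see Theorem \ref{RT} and Lemma \ref{regular}):

\begin{theorem}\label{C}
Let $\gm$ be a generic regular Eisenstein ideal whose characters have conductor dividing $Np$. Then
\[
R\cong\T^{\mathrm{red}}\cong W(\F)[[X_1,\dots,X_5]],
\]
and every continuous $\rho:G_{K,S}\to\GL_2(\overline{\Q}_p)$ with $\overline\rho^{\mathrm{ss}}=\overline\chi_1\oplus\overline\chi_2$ has a non-zero eigenspace in completed cohomology.
\end{theorem}

In Corollary \ref{CM} we verify these hypotheses for the non-cuspidal base change forms $\theta_{\varphi/K}$ considered in \cite{Pal}. They hold for all but finitely many $p$, once the anomalous primes are excluded in weight $(0,0)$.

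These results fall short of the full conjectures in three ways. Outside the cases above we obtain only the lower bound for $\dim\T$. We do not treat ramified $p$ or non-generic ideals. Finally, we prove pro-modularity, and make no claim that de Rham points are classical.

\section{Completed cohomology of Bianchi manifolds}\label{S2}

In this section we set up completed homology and the big Hecke algebra, and we check that sums of characters are pro-modular.

\subsection{Notations}

Throughout, $K$ is an imaginary quadratic field of discriminant $-D_K$ and $p\nmid 2D_K$. Let $N$ be a multiple of $D_K$ prime to $p$, let $S$ be the set of primes dividing $Np$, and let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$. We write $\omega$ for the mod $p$ cyclotomic character and $(-)^\vee$ for the Pontryagin dual.

Let $\F\supset\F_{p^2}$ be a finite field, $\roi=W(\F)$ and $E=\roi[1/p]$. We enlarge $\F$ whenever convenient, which affects none of the statements.

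Let $H_n\subset\GL_2(\roi_K\otimes\Z_p)$ be the principal congruence subgroup of level $p^n$. Then $H=H_1$ is a uniform pro-$p$ group of dimension $8$, and we put $\Lambda=\roi[[H]]$. For $n\geqslant1$ let
\[
Y_n=\GL_2(K)\backslash\big(\mathcal{H}_3\times\GL_2(\A_K^f)/U(Np^n)\big),
\]
where $\mathcal H_3$ is hyperbolic $3$-space and $U(Np^n)$ is the principal congruence subgroup. The abstract Hecke algebra is $\mathbf{T}=\roi[T_\gl,S_\gl^{\pm1}:\gl\nmid Np]$, and the Hecke polynomial at $\gl$ is $P_\gl(X)=X^2-T_\gl X+\mathrm{N}(\gl)S_\gl$.

\subsection{Towers}\label{towers}

We use the following formalism both for $\GL_2$ and for $\mathrm U(2,2)$ (see \cite{CE}, \cite{GN}, \cite{NT}). Let $X_n\to X_1$ be a $p$-adic congruence tower of oriented locally symmetric manifolds of dimension $e$, with uniform Galois group $G$. There are bounded complexes $C$ and $C^{\mathrm{BM}}$ of finite free $\roi[[G]]$-modules such that
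\[
H^i(X_1,V)=H^i(\Hom_G(C,V)),\qquad H_c^i(X_1,V)=H^i(\Hom_G(C^{\mathrm{BM}},V))
\]
for continuous $G$-modules $V$. Put $\wH^i(X,V)=\varinjlim_n H^i(X_n,V)$ for $V=\F$ or $E/\roi$, and similarly with compact supports. Then $H_i(C)=\wH^i(X,E/\roi)^\vee$ and $H_i(C/p)=\wH^i(X,\F)^\vee$, and likewise for $C^{\mathrm{BM}}$.

Hecke operators away from $S$ act on these complexes up to homotopy. The localization at a maximal ideal $\gm$ is a direct summand, and we always choose a minimal model for it. Thus $C_\gm$ is zero in degree $i$ exactly when $H^i(X_1,\F)_\gm=0$, and similarly for $C^{\mathrm{BM}}_\gm$ and $H^i_c$.

Let $\iota$ be the involution $[UgU]\mapsto[Ug^{-1}U]$. Poincar\'e duality gives
\begin{equation}\label{PD}
C_\gm^{\mathrm{BM}}\simeq\Hom_{\roi[[G]]}(C_{\iota\gm},\roi[[G]])[e],
\end{equation}
under which a Hecke operator $t$ corresponds to the transpose of $\iota(t)$. Here and below, right modules are made into left modules by $g\mapsto g^{-1}$.

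The cohomology with coefficients in $\F$ of a compact nilmanifold dies in positive degrees in its $p$-adic tower. In particular, the Borel--Serre boundary of $Y_n$, which is a union of tori, satisfies $\wH^1(\partial Y,\F)=0$.

\subsection{Generic ideals and the big Hecke algebra}

\begin{definition}
A maximal ideal $\gm\subset\mathbf T$ with residue field $\F$ is \textit{generic} if there is a prime $\ell\notin S$, split in $K$ as $\gl\overline\gl$, such that for each of $P_\gl$ and $P_{\overline\gl}$ the ratio of the two roots modulo $\gm$ is different from $\ell^{\pm1}$.
\end{definition}

If $\gm$ is generic then so is $\iota\gm$. On $H^0(Y_n,\F)$ the roots of $P_\gl$ have the form $a,a\ell$, so $H^0(Y_n,\F)_\gm=0$. From now on $\gm$ is generic, and we put
\[
M_\gm=\wH^1(Y,E/\roi)_\gm^\vee .
\]

\begin{lemma}\label{pd1}
The complex $C_\gm$ of the tower $Y_n$ is a free resolution of $M_\gm$ placed in degrees $2$ and $1$. In particular $M_\gm$ has projective dimension at most $1$ over $\Lambda$, and $M_\gm/p=\wH^1(Y,\F)_\gm^\vee$.
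\end{lemma}

\begin{proof}
The complex lies in degrees $1$ and $2$, because $\gm$ is generic and $Y_1$ is non-compact. Its second homology is a submodule of a free module. It has rank zero, since $\mathrm{SL}_2(\mathbb C)$ has no discrete series \cite{CE09}. Hence it is zero.
\end{proof}

Suppose $M_\gm\neq0$. The \textit{big Hecke algebra} $\T$ is the closure of the image of $\mathbf T$ in the profinite ring $\End_\Lambda(M_\gm)$. It is a local ring. By Scholze \cite[\S V.4]{Sch} and passage to the limit, there are a closed nilpotent ideal $J\subset\T$ and a continuous two-dimensional determinant of $G_{K,S}$ with values in $\T/J$ whose characteristic polynomial at $\mathrm{Frob}_\gl$ is $P_\gl$. Let $\overline\rho_\gm$ be the residual semisimple representation, and let $R$ be the universal deformation ring of its determinant in the sense of \cite{Ch}. Then $R$ is Noetherian and we have a surjection
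\begin{equation}\label{RtoT}
R\longrightarrow\T/J .
\end{equation}
We say that $\gm$ is \textit{Eisenstein} if $\overline\rho_\gm$ is a sum of two characters.

\begin{lemma}\label{eispoints}
Let $\roi'$ be the ring of integers of a finite extension of $E$, and let $\chi_1,\chi_2:G_{K,S}\to\roi'^\times$ be continuous characters of conductor dividing $Np^\infty$. Suppose that the ideal $\gm$ attached to $\overline\chi_1\oplus\overline\chi_2$ is generic. Then $M_\gm\neq0$, and $\chi_1\oplus\chi_2$ comes from a homomorphism $\T\to\roi'$.
\end{lemma}

\begin{proof}
Let $x:\mathbf T\to\roi'$ be the eigensystem of $\chi_1\oplus\chi_2$. Fix $a\geqslant1$ and take $n$ large. The module $H^0(\partial Y_n,\roi'/p^a)$ consists of the functions on $B(K)\backslash\GL_2(\A_K^f)/U(Np^n)$, where $B$ is the Borel subgroup. For any two ray class characters modulo $Np^n$, it contains a vector of the induced representation that takes the value $1$ at the identity. Choosing the characters suitably, we get an eigenvector for $x\circ\iota$ that spans a free $\roi'/p^a$-module.

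Since $\iota\gm$ is generic, this module injects into $H^1_c(Y_n,\roi'/p^a)_{\iota\gm}$, which is dual to $H^2(Y_n,\roi'/p^a)_\gm$. By Lemma \ref{pd1}, $\mathbf T$ acts on the last group through a finite quotient of $\T$. So $x$ modulo $p^a$ extends continuously to $\T$ for every $a$.
\end{proof}

\section{Singular supports and infinitesimal characters}\label{S3}

This section is local. We recall singular supports, and in Proposition \ref{key} we bound the singular support of the special fibre of a family with an infinitesimal character.

\subsection{Singular supports}

Let $G$ be a uniform pro-$p$ group with Lie lattice $p\lie$, and let $x_1,\dots,x_d$ be a $\Z_p$-basis of $\lie$. Put $b_i=\exp(px_i)-1$ and $\Omega=\F[[G]]$. For the filtration by powers of the maximal ideal,
\[
\gr\Omega=\F[b_1,\dots,b_d]=\mathrm{Sym}(\lie\otimes\F),
\]
where $b_i$ corresponds to $x_i$. The \textit{singular support} of a finitely generated $\Omega$-module $W$ is the support $\Sing(W)\subset\lie^*\otimes\overline\F_p$ of $\gr W$. It is a closed cone, and its dimension is the Gelfand--Kirillov dimension of $W^\vee$.

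We use the following standard facts (see \cite{LvO}, \cite{Ve}). The singular support of an extension is the union of those of its two terms, and $\Sing(\Ext^i_\Omega(W,\Omega))\subset\Sing(W)$. For a finitely generated $\roi[[G]]$-module $M$, the \textit{grade} $j(M)$ is the least $i$ with $\Ext^i_{\roi[[G]]}(M,\roi[[G]])\neq0$. If $M\ne0$ is killed by $p$, then $j(M)=d+1-\dim\Sing(M)$. Since $\roi[[G]]$ is Auslander regular, we have:
\begin{equation}\label{purity}
\text{if $M$ has projective dimension $\leqslant i$ and $0\neq M'\subset M$, then $j(M')\leqslant i$.}
\end{equation}

Let $A=\roi[[X_1,\dots,X_m]]$, with maximal ideal $\gm_A$.

\begin{definition}
A \textit{family over $A$} is a finitely generated $\roi[[G]]$-module $M$ with a continuous action of $A$ commuting with $G$. We put $\Sigma(M)=\Sing(M/\gm_AM)$ and $\delta(M)=\dim(A/\mathrm{Ann}_AM)$.
\end{definition}

\begin{lemma}\label{formal}
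Let $M$ be a family over $A$.

i) If $0\to M'\to M\to M''\to0$ is exact, then $\Sigma(M)=\Sigma(M')\cup\Sigma(M'')$.

ii) If $pM=0$, then $\Sigma(\Ext^i_\Omega(M,\Omega))\subset\Sigma(M)$ for all $i$.

iii) If $M\neq0$, then $j(M)\geqslant d+1-\dim\Sigma(M)-\delta(M)$.
\end{lemma}

\begin{proof}
For i), only the inclusion $\Sigma(M')\subset\Sigma(M)$ needs proof. The ring $A[[G]]$ is Noetherian and $\gm_A$ is central, so the Artin--Rees lemma gives $M'\cap\gm_A^cM\subset\gm_AM'$ for some $c$. Hence $M'/\gm_AM'$ is a subquotient of $M/\gm_A^cM$, which is a successive extension of quotients of $M/\gm_AM$.

We prove ii) and iii) by induction on $\delta(M)$. An ideal $\gq\subset A$ that is maximal among annihilators of non-zero elements of $M$ is prime, and $M[\gq]$ is a subfamily that is torsion-free over $A/\gq$. So $M$ has a finite filtration whose steps are of this kind. By i) and the long exact sequence, we may assume that $M$ is torsion-free over $A/\gq$. If $\gq=\gm_A$, both assertions were recalled above. Otherwise choose $t\in\gm_A\setminus\gq$. Then $t$ is injective on $M$, we have $\delta(M/t)<\delta(M)$, and
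\[
\Ext^i(M,-)/t\hookrightarrow\Ext^{i+1}(M/t,-),
\]
where the second argument is $\Omega$ for ii) and $\roi[[G]]$ for iii). This gives ii). By Nakayama's lemma it also gives $j(M)\geqslant j(M/t)-1$, and hence iii).
\end{proof}

\subsection{Symbols}\label{symbols}

Elements of $A[[G]]$ are series $\sum a_{I,\alpha}X^Ib^\alpha$ with $a_{I,\alpha}\in\roi$, where $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. For rational $\beta,\gamma\in(0,1)$ put
\[
w\Big(\sum a_{I,\alpha}X^Ib^\alpha\Big)=\min_{I,\alpha}\big(v_p(a_{I,\alpha})+\gamma|I|+\beta|\alpha|\big).
\]
By \cite[\S4]{ST}, $w$ is a valuation on $A[[G]][1/p]$, and the graded ring is the commutative ring $\F[\epsilon^{\pm1},X,b]$, where $\epsilon$ is the symbol of $p$. We extend $w$ to free modules by taking the minimum over coordinates, and write $\sigma(y)$ for the symbol of $y\neq0$.

Let $M$ be a family over $A$. Choose a presentation
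\[
0\longrightarrow\mathcal K\longrightarrow A[[G]]^h\longrightarrow M\longrightarrow0,
\]
and denote the standard basis by $e_1,\dots,e_h$. Put $\overline M=M/\gm_AM$. Sending every $X_i$ to $0$ gives a surjection
\[
\vartheta:\F[\epsilon^{\pm1},X,b]^h\longrightarrow(\gr\overline M)[\epsilon^{\pm1}].
\]

\begin{lemma}\label{standard}
Suppose $M$ has no $p$-torsion. There is an integer $c\geqslant1$ such that, if $c\gamma<1$ and $c\beta<\gamma$, then $\vartheta(\sigma(y))=0$ for every non-zero $y\in\mathcal K[1/p]$.
\end{lemma}

\begin{proof}
Order the monomials $X^Ib^\alpha e_i$ first by $|I|$, then by $|\alpha|$, and then lexicographically. This is a well-ordering. The \textit{leading monomial} of an element not divisible by $p$ is the least monomial having a unit coefficient. Let $\mathcal L$ be the set of leading monomials of elements of $\mathcal K$. Since $\gr\Omega$ is a polynomial ring, $\mathcal L$ is stable under increasing the exponents. By Dickson's lemma it is generated by the leading monomials of finitely many $g_1,\dots,g_u\in\mathcal K$. Let $c\geqslant 1$ bound the total degrees of these monomials.

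Let $\mathcal B\subset A[[G]]^h$ be the set of series involving no monomial of $\mathcal L$. Then $\mathcal B\cap\mathcal K=0$. Indeed, as $M$ has no $p$-torsion, a non-zero element of the intersection could be divided by $p$ until it had a leading monomial, and this monomial would lie both in and outside $\mathcal L$.

Let $X^Ib^\alpha e_i$ be the leading monomial of $g_j$. The inequalities on $\beta$ and $\gamma$ give
\[
\gamma|I|+\beta|\alpha|<\min\big(1,\gamma(|I|+1)\big).
\]
So $\sigma(g_j)$ is the sum of the terms of $g_j$ modulo $p$ of bidegree $(|I|,|\alpha|)$, and has the same leading monomial. If $I\neq0$, then clearly $\vartheta(\sigma(g_j))=0$. If $I=0$, then $\sigma(g_j)$ is the initial form of the image of $g_j$ in $\Omega^h$. This image is a relation for $\overline M$, so again $\vartheta(\sigma(g_j))=0$.

The graded pieces of $\F[\epsilon,X,b]^h$ are finite dimensional. By the division algorithm, each homogeneous element is therefore a homogeneous combination of the $\sigma(g_j)$ plus an element of $\gr\mathcal B$. By successive approximation, every $y\in A[[G]]^h$ can be written as $\sum q_jg_j+y'$ with $y'\in\mathcal B$ and $w(q_jg_j)\geqslant w(y)$. If $y\in\mathcal K$ then $y'=0$. Thus $\sigma(y)$ is a combination of the $\sigma(g_j)$, and the lemma follows.
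\end{proof}

\subsection{Families with an infinitesimal character}

Now let $\mathcal G$ be a reductive group scheme over $\Z_p$ with $\mathcal G_\roi\cong\GL_4$. Let $\lie$ be its Lie algebra and $G=\ker(\mathcal G(\Z_p)\to\mathcal G(\F_p))$. The trace form identifies $\lie^*\otimes\overline\F_p$ with $M_4(\overline\F_p)$. Let $\Fr$ be the bijection of $\lie^*\otimes\overline\F_p$ that raises each coordinate $\xi(x_i)$ to the $p$-th power. It preserves the nilpotent cone, which is defined over $\F_p$. Put
\[
\mathcal N=\{\xi\in\lie^*\otimes\overline\F_p:\ \xi+t\,\Fr(\xi)\text{ is nilpotent for all }t\in\overline\F_p\}.
\]

For $1\leqslant k\leqslant4$ let $c_k\in\mathrm{Sym}^k(\lie\otimes\roi)$ be the $k$-th coefficient of the characteristic polynomial. The Capelli determinant provides a central element $z_k$ of the enveloping algebra of $\lie\otimes\roi$, of degree $k$ and with top term $c_k$.

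Let $D$ be the algebra of $E$-valued locally analytic distributions on $G$. It is the inverse limit of the completions $D_\beta$ of $\roi[[G]][1/p]$ for the valuations $w$, and it is flat over $\roi[[G]]$ \cite[\S4]{ST}. It contains $\lie$ through $px_i=\log(1+b_i)$, and the $z_k$ are central in it.

Let $M$ be a family over $A$. Some power of $X_i$ maps $M$ into $(p,b_1,\dots,b_d)M$, so it is given on generators by a matrix whose entries have positive valuation. Hence every rigid analytic function on the open unit polydisc converges as an endomorphism of each $D_\beta\otimes_{\roi[[G]]}M$, and acts on $D\otimes_{\roi[[G]]}M$. This observation is due to Pan \cite{Pan2}.

\begin{definition}
The family $M$ \textit{has an infinitesimal character} if there are rigid analytic functions $s_1,\dots,s_4$ on the open unit polydisc over $E$ such that $z_k=s_k(X)$ on $D\otimes_{\roi[[G]]}M$.
\end{definition}

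\begin{proposition}\label{key}
If $M$ has no $p$-torsion and has an infinitesimal character, then $\Sigma(M)\subset\mathcal N$.
\end{proposition}

\begin{proof}
Take $c$ as in Lemma \ref{standard} and fix $\gamma$ with $c\gamma<1$. Put $\beta=1/(p^{n+1}-p^n)$, where $n$ will be large. Let $\widehat A$ be the completion of $A[[G]][1/p]$ for $w$. It contains $D_\beta$ and the $s_k$, and $w(s_k)$ does not depend on $n$.

The terms of $\log(1+b_i)$ of least valuation are exactly those of degrees $p^n$ and $p^{n+1}$. Therefore
\[
w(x_i)=\frac1{p-1}-n-1<0,\qquad \sigma(x_i)=\epsilon^{-n-1}\big(b_i^{p^n}+\epsilon^{-1}b_i^{p^{n+1}}\big).
\]
These symbols are algebraically independent, and $c_k$ is non-zero modulo $p$. So $w(z_k)=k\,w(x_1)$, and the terms of $z_k$ of degree less than $k$ do not contribute to its symbol. For $n$ large we have $c\beta<\gamma$ and $w(z_k)<w(s_k)$, so that
\begin{equation}\label{symbol}
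\sigma(z_k-s_k)=\epsilon^{-k(n+1)}\,c_k\Big(\big(b_i^{p^n}+\epsilon^{-1}b_i^{p^{n+1}}\big)_i\Big).
\end{equation}

Let $\widehat M$ be the quotient of $\widehat A^h$ by the closure of $\mathcal K[1/p]$. The natural map $D_\beta\otimes M\to\widehat M$ is continuous, $D_\beta$-linear and commutes with the $X_i$. Hence it commutes with $s_k$, and $(z_k-s_k)e_i$ lies in the closure of $\mathcal K[1/p]$ for each $i$. Its symbol is then the symbol of an element of $\mathcal K[1/p]$. By Lemma \ref{standard}, the element (\ref{symbol}) annihilates $(\gr\overline M)[\epsilon^{\pm1}]$.

It follows that the coefficient of each power of $\epsilon$ in (\ref{symbol}) annihilates $\gr\overline M$. Thus, for $\xi\in\Sigma(M)$, all $t$ and all $k$, we have $c_k(\Fr^n\xi+t\,\Fr^{n+1}\xi)=0$. Applying $\Fr^{-n}$ to these nilpotent matrices gives $\xi\in\mathcal N$.
\end{proof}

\section{Hecke eigenspaces modulo \texorpdfstring{$p$}{p}}\label{S4}

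In this section we apply Proposition \ref{key} to $\mathrm U(2,2)$. In Section \ref{boundary} we descend to Bianchi manifolds and prove Theorem \ref{A}.

\subsection{The unitary group}\label{unitary}

Let $\mathcal G$ be the quasi-split unitary group in four variables attached to $K/\Q$, with its standard integral model. As $p$ is unramified, $\mathcal G$ is reductive over $\Z_p$, and an embedding $\tau:K\to E$ gives $\mathcal G_\roi\cong\GL_4$. Let $G_n\subset\mathcal G(\Z_p)$ be the principal congruence subgroup of level $p^n$ and $G=G_1$. Let $X_n$ be the locally symmetric space of $\mathcal G$ of principal level $Np^n$. It has real dimension $8$.

We use the Hecke algebra $\widetilde{\mathbf T}$ generated by the spherical operators at the primes $\ell\notin S$ that split in $K$. For $\ell=\gl\overline\gl$, the identification $\mathcal G(\Q_\ell)=\GL_4(K_\gl)$ gives a Hecke polynomial $\widetilde P_\gl$ of degree $4$. A maximal ideal $\gn\subset\widetilde{\mathbf T}$ is \textit{generic} if, for some such $\ell$, the roots of $\widetilde P_\gl$ modulo $\gn$ satisfy $\alpha_i/\alpha_j\neq\ell$ for all $i\neq j$. This condition is preserved by $\iota$.

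We need three known results.

\begin{itemize}
\item[(a)] If $\gn$ is generic, then $H^i(X_n,\F)_\gn=0$ for $i<4$ and $H^i_c(X_n,\F)_\gn=0$ for $i>4$. This is the theorem of Caraiani and Scholze \cite[Thm 1.1]{CS}. Its additional hypotheses, on the field and on the length of the residual representation, were removed by Koshikawa \cite[Thm 1.3]{Ko}; see also \cite[\S2.1]{CN}.

\item[(b)] Let $V$ be an irreducible algebraic representation of $\mathcal G$ over $\overline\Q_p$ with regular highest weight. Then the image $H^4_!(X_1,V)$ of $H_c^4(X_1,V)$ in $H^4(X_1,V)$ is the cuspidal cohomology \cite{LS}, so it is spanned by Hecke eigenvectors. Each eigenvector has a Galois representation $G_{K,S}\to\GL_4(\overline\Q_p)$ with characteristic polynomials $\widetilde P_\gl$. This representation is de Rham, and its $\tau$-Hodge--Tate weights give the infinitesimal character of $V$, up to a normalization independent of $V$ (see \cite[Thm 2.3.3]{ACC} and \cite[\S2.1]{CN}).

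\item[(c)] Consider a continuous determinant of the Galois group of a $p$-adic field with values in a complete Noetherian local $\roi$-algebra with finite residue field. The coefficients of its $\tau$-Sen polynomial are rigid analytic functions on the generic fibre. This is Sen's theory in families \cite{Sen}; for determinants see \cite{DPS1} and \cite{PQ}.
\end{itemize}

The group $\mathcal G$ has three standard proper parabolic subgroups: the Siegel parabolic $P$, the Klingen parabolic $Q$, and their intersection. The Levi subgroup $L$ of $P$ is $\mathrm{Res}_{K/\Q}\GL_2$, and that of $Q$ is $\mathrm{Res}_{K/\Q}\mathbb G_m\times\mathrm U(1,1)$. The Borel--Serre boundary $\partial$ has three corresponding strata. Each is a union of nilmanifold bundles over locally symmetric spaces of the Levi subgroup, which have dimensions $3$, $2$ and $0$ respectively. By the end of Section \ref{towers},
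\begin{equation}\label{bdryvanish}
\wH^i(\partial,\F)=\wH^i(\partial,E/\roi)=0\qquad\text{for }i\geqslant4 .
\end{equation}

\subsection{Cusp forms and the middle degree}

Let $\gn$ be generic and put $M=H_4(C_\gn)$, where $C$ now denotes the complex of the tower $X_n$.

\begin{lemma}\label{middle}
The complex $C_\gn$ is a free resolution of $M$ starting in degree $4$. The natural map embeds $M$ in the degree $4$ term $\mathcal P$ of $C_\gn^{\mathrm{BM}}$. In particular $M$ has no $p$-torsion.
\end{lemma}

\begin{proof}
By (a), $C_\gn$ lies in degrees $\geqslant4$ and $C^{\mathrm{BM}}_\gn$ lies in degrees $\leqslant4$. By (\ref{bdryvanish}), the map $H_i(C_\gn)\to H_i(C_\gn^{\mathrm{BM}})$ is injective for $i\geqslant4$. Its target is zero for $i>4$, and is a submodule of $\mathcal P$ for $i=4$.
\end{proof}

Thus $H^4(X_1,V)_\gn=\Hom_G(M,V)$. Let $\mathcal E$ be the set of maps $f:M\to V_f$ that are Hecke eigenvectors in $H^4_!(X_1,V_f)_\gn$, with $V_f$ of regular highest weight.

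\begin{lemma}\label{capture}
The map $D\otimes_{\roi[[G]]}M\to\prod_{f\in\mathcal E}V_f$ is injective, and so is its restriction to $M$.
\end{lemma}

\begin{proof}
We first show that a distribution $\mu\in D$ acting as zero on every regular $V$ is zero. Let $\Delta$ be the product of the leading principal minors on $\GL_4$. It is a highest weight matrix coefficient for a regular weight $\nu$, and $\Delta\equiv1$ modulo $p$ on $G$. Let $\phi$ be a matrix coefficient of an algebraic representation $V_0$. Then $\phi\Delta^{p^a}$ is a matrix coefficient of $V_0\otimes V_{p^a\nu}$, all of whose constituents are regular when $a$ is large. Since $\Delta^{p^a}\to1$ as an analytic function on $G$, we obtain $\mu(\phi)=0$. Now $G$ is a closed submanifold of $M_4(\roi_K\otimes\Z_p)$, so Amice's theorem shows that polynomial functions are dense in the locally analytic functions on $G$. Hence $\mu=0$.

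By Lemma \ref{middle} and flatness, $M$ embeds in $D\otimes M$, which embeds in the free module $D\otimes\mathcal P$. So a non-zero element of $D\otimes M$ has non-zero image under some $G$-map $g:\mathcal P\to V$ with $V$ regular. As $\mathcal P$ is the top term of $C_\gn^{\mathrm{BM}}$, the map $g$ is a cocycle and defines a class in $H^4_c(X_1,V)_\gn$. The image of this class in $H^4(X_1,V)_\gn$ is $g|_M$. By (b), $g|_M$ is a finite sum of elements of $\mathcal E$.
\end{proof}

\begin{proposition}\label{unitarybound}
Let $\gn$ be generic. There are $t_1,\dots,t_m\in\gn$ such that
\[
\Sing\Big(\big(\wH^2_c(X,\F)_\gn[t_1,\dots,t_m]\big)^\vee\Big)\subset\mathcal N .
\]
\end{proposition}

\begin{proof}
We apply the above to the generic ideal $\iota\gn$, so that now $M=H_4(C_{\iota\gn})$. By (\ref{PD}) and Lemma \ref{middle},
\begin{equation}\label{ext2}
\wH^2_c(X,\F)_\gn^\vee\cong\Ext^2_\Omega(M/p,\Omega).
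\end{equation}
We may therefore assume $M\neq0$. Let $\widetilde\T$ be the closure of the image of $\widetilde{\mathbf T}$ in $\End_G(M)$. It is a profinite local ring. Each $f\in\mathcal E$ defines a continuous character $x_f$ of $\widetilde\T$, and these characters are jointly injective by Lemma \ref{capture}.

Frobenius elements at split primes are dense in $G_{K,S}$. So the representations in (b) glue to a continuous determinant with values in $\widetilde\T$ \cite[Ex. 2.32]{Ch}. Hence $\widetilde\T$ is a quotient of a universal deformation ring, and is Noetherian. Choose $t_1,\dots,t_m\in\gn$ such that $X_i\mapsto\iota(t_i)$ defines a surjection $A\to\widetilde\T$. This makes $M$ a family over $A$.

By (b), the scalar by which $z_k$ acts on $V_f$ is a fixed polynomial in the coefficients of the $\tau$-Sen polynomial at $x_f$. By (c), it is the value at $x_f$ of a rigid function on the generic fibre of $\widetilde\T$. This generic fibre is closed in the open unit polydisc, which is quasi-Stein, so the function extends to a function $s_k$ on the polydisc. Every $f\in\mathcal E$ kills the image of $z_k-s_k$ on $D\otimes M$. By Lemma \ref{capture}, $M$ has an infinitesimal character.

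Proposition \ref{key} gives $\Sigma(M/p)=\Sigma(M)\subset\mathcal N$. The result follows from (\ref{ext2}) and part ii) of Lemma \ref{formal}.
\end{proof}

\subsection{The boundary}\label{boundary}

We identify $G\cap L(\Q_p)$ with $H$. Let $\mathcal S:\widetilde{\mathbf T}\to\mathbf T$ be the unnormalized Satake homomorphism. If $P_\gl$ has roots $\alpha_1,\alpha_2$ and $P_{\overline\gl}$ has roots $\alpha_1',\alpha_2'$, then $\mathcal S(\widetilde P_\gl)$ has roots
\begin{equation}\label{satake}
\alpha_1,\quad\alpha_2,\quad\ell^3/\alpha_1',\quad\ell^3/\alpha_2'
\end{equation}
(see \cite[\S2.2]{ACC}). The Siegel stratum is usually isolated by assuming that $\gm$ is not Eisenstein. In degree one, genericity is enough.

\begin{lemma}\label{embed}
Suppose $\gn=\mathcal S^{-1}(\gm)$ is generic. There is a $G$-equivariant injection
\[
\mathrm{Ind}_{G\cap P}^G\,\wH^1_c(Y,\F)_\gm\hookrightarrow\wH^2_c(X,\F)_\gn
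\]
that is $\widetilde{\mathbf T}$-equivariant through $\mathcal S$.
\end{lemma}

\begin{proof}
The Siegel stratum $\partial_P$ of $X_n$ contains, as an open and closed subset, a nilmanifold bundle over $Y_n$. Its translates by the cosets of $(G\cap P)G_n$ in $G$ are disjoint. Pullback along the bundle is injective on $H^1_c$, because the fibres are compact and connected, and it is equivariant through $\mathcal S$ (see \cite[\S V.2]{Sch} or \cite{NT}). In the limit, the induced representation embeds in $\wH^1_c(\partial_P,\F)_\gn$.

The complement $Z$ of the open stratum $\partial_P$ in $\partial$ is the closure of the Klingen stratum $\partial_Q$. So $\wH^0(Z,\F)$ embeds in $\wH^0(\partial_Q,\F)$, which is a space of locally constant functions on $Q(\Q)\backslash\mathcal G(\A_f)$. By strong approximation, these functions are left invariant under the finite adelic points of $\mathrm{SU}(1,1)$ and of the unipotent radical of $Q$. At a split prime $\ell$, they therefore lie in a representation of $\GL_4(\Q_\ell)$ induced from $\GL_1\times\GL_2\times\GL_1$, with $\mathrm{SL}_2(\Q_\ell)$ acting trivially. In every eigensystem that occurs, $\widetilde P_\gl$ has two roots $a,a\ell$. Hence $\wH^0(Z,\F)_\gn=0$, and $\wH^1_c(\partial_P,\F)_\gn$ embeds in $\wH^1(\partial,\F)_\gn$.

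Finally, $\wH^1(X,\F)_\gn=0$ by (a), so $\wH^1(\partial,\F)_\gn$ embeds in $\wH^2_c(X,\F)_\gn$.
\end{proof}

\begin{theorem}\label{GK}
Let $\gm\subset\mathbf T$ be generic. There are $t_1,\dots,t_m\in\gm$ such that the representations
\[
\wH^1_c(Y,\F)_\gm[t_1,\dots,t_m]\qquad\text{and}\qquad\wH^1(Y,\F)_\gm[t_1,\dots,t_m]
\]
of $H$ have Gelfand--Kirillov dimension at most $2$. Consequently Theorem \ref{A} holds.
\end{theorem}

\begin{proof}
Since $\wH^1(\partial Y,\F)=0$, the module $\wH^1(Y,\F)$ is a quotient of $\wH^1_c(Y,\F)$. By part i) of Lemma \ref{formal}, it suffices to treat $\wH^1_c$.

Let $\ell$ be a prime at which $\gm$ is generic. We may replace $N$ by $Nq^a$, for a prime $q\nmid p\ell$, because $H^0_c=0$ and so pullback is injective on $H^1_c$. We may then twist by $\psi\circ\mathrm N\circ\det$, where $\psi$ is an $\F^\times$-valued Dirichlet character modulo $q^a$. The twist is $H$-equivariant, and multiplies $\alpha_1,\alpha_2,\alpha_1',\alpha_2'$ by a common factor $u=\psi(\ell)^{\pm1}$. In (\ref{satake}) it preserves the ratio of the first two roots and that of the last two, and multiplies the other ratios by $u^{\pm2}$. Taking $a$ and $\F$ large, we can give $u$ arbitrarily large order. So we may assume that $\gn=\mathcal S^{-1}(\gm)$ is generic.

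Let $t_1,\dots,t_m$ be the images under $\mathcal S$ of the operators of Proposition \ref{unitarybound}, and let $W$ be the dual of $\wH^1_c(Y,\F)_\gm[t_1,\dots,t_m]$. By Lemma \ref{embed},
\[
\Sing\big(\F[[G]]\otimes_{\F[[G\cap P]]}W\big)\subset\mathcal N .
\]
Write $\lie=\mathfrak u^-\oplus\mathfrak h\oplus\mathfrak u$, where $\mathfrak h$ and $\mathfrak h\oplus\mathfrak u$ are the Lie algebras of $L$ and $P$. The graded module of the induced module is $\mathrm{Sym}(\mathfrak u^-\otimes\F)\otimes\gr W$, with $\mathfrak u$ acting as zero. Its support consists of the $\xi$ that vanish on $\mathfrak u$ and satisfy $\xi|_{\mathfrak h}\in\Sing(W)$. In particular it contains $\Sing(W)$, extended by zero on $\mathfrak u^-\oplus\mathfrak u$. This extension commutes with $\Fr$ and identifies $\mathfrak h^*\otimes\overline\F_p$ with the block diagonal matrices.

Since $\mathfrak h=M_2(\roi_K\otimes\Z_p)$, a point of $\mathfrak h^*\otimes\overline\F_p$ is a pair $(y_1,y_2)$ of $2\times2$ matrices. We have shown that, for a point of $\Sing(W)$, both components of $(y_1,y_2)+t\,\Fr(y_1,y_2)$ are nilpotent for every $t$. Two nilpotent $2\times2$ matrices with nilpotent sum are linearly dependent. Write $y^{(p)}$ for the entrywise $p$-th power of $y$.

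If $p$ splits, then $\Fr(y_1,y_2)=(y_1^{(p)},y_2^{(p)})$. So each $y_i$ lies on one of the $p+1$ nilpotent lines defined over $\F_p$.

If $p$ is inert, then $\Fr(y_1,y_2)=(y_2^{(p)},y_1^{(p)})$. If both $y_i$ are non-zero, each lies on a nilpotent line defined over $\F_{p^2}$. If one is zero, the other lies in the nilpotent cone, which has dimension $2$.

In both cases $\dim\Sing(W)\leqslant2$, as required.

For the last assertion, $H^1_c(Y_n,\F)_\gm$ and $H^1(Y_n,\F)_\gm$ embed in the $H_n$-invariants of their limits, because the corresponding groups in degree zero vanish. The $H_n$-coinvariants of a finitely generated $\F[[H]]$-module $W$ are killed by the $8p^{n-1}$-th power of the maximal ideal. Their dimension is therefore $O(p^{n\dim\Sing(W)})$.
\end{proof}

\section{The big Hecke algebra of non-cuspidal Bianchi modular forms}\label{S5}

In this section we deduce Theorems \ref{B} and \ref{C}, and then specialize to non-cuspidal base change forms. Throughout, $\gm$ is generic and $M_\gm\neq0$. By Lemma \ref{eispoints}, the second condition is automatic for Eisenstein ideals whose characters have conductor dividing $Np$.

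\subsection{Dimension and \texorpdfstring{$R=\T$}{R=T}}

By (\ref{RtoT}) we can choose a continuous homomorphism $A=\roi[[X_1,\dots,X_m]]\to\T$ that surjects onto $\T/J$. Then $M_\gm$ is a family over $A$ for the group $H$, and $A/\mathrm{Ann}_AM_\gm$ has the same reduced quotient as $\T$.

\begin{lemma}\label{grade}
Every non-zero subquotient $M'$ of the family $M_\gm$ satisfies
\[
j(M')\geqslant7-\delta(M').
\]
\end{lemma}

\begin{proof}
Each operator $t_i$ of Theorem \ref{GK} differs from an element of $\gm_A$ by an element of $J$, so it acts nilpotently on $M_\gm/\gm_AM_\gm$. This module is thus a successive extension of quotients of $M_\gm/(p,t_1,t_2,\dots)M_\gm$. By Lemma \ref{pd1} and Theorem \ref{GK}, $\dim\Sigma(M_\gm)\leqslant2$. Now apply parts i) and iii) of Lemma \ref{formal} with $d=8$.
\end{proof}

\begin{theorem}\label{dimension}
Every irreducible component of $\Spec\T$ has dimension at least $6$.
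\end{theorem}

\begin{proof}
Let $\gq$ be a prime of $A$ that is minimal over $\mathrm{Ann}_AM_\gm$. A finite set of $\Lambda$-generators embeds $A/\mathrm{Ann}_AM_\gm$ in a finite power of $M_\gm$, so $M_\gm[\gq]\neq0$. By Lemma \ref{pd1}, (\ref{purity}) and Lemma \ref{grade},
\[
1\geqslant j(M_\gm[\gq])\geqslant7-\dim A/\gq .\qedhere
\]
\end{proof}

The flatness argument in the next proof follows Gee and Newton \cite{GN}.

\begin{theorem}\label{RT}
Suppose that $R$ is a quotient of $\roi[[X_1,\dots,X_5]]$. Then:

i) $R\cong\T^{\mathrm{red}}\cong\roi[[X_1,\dots,X_5]]$.

ii) $M_\gm$ is faithfully flat over $R$, for any continuous lift $R\to\T$ of this isomorphism. In particular $M_\gm$ has no $p$-torsion.

iii) For every continuous $\rho:G_{K,S}\to\GL_2(\overline\Q_p)$ with $\overline\rho^{\mathrm{ss}}=\overline\rho_\gm$, the completed cohomology $\Hom_\roi^{\mathrm{cts}}(M_\gm,\roi)\otimes_\roi\overline\Q_p$ contains a non-zero eigenvector on which $P_\gl(X)=\det(X-\rho(\mathrm{Frob}_\gl))$ for all $\gl\nmid Np$.
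\end{theorem}

\begin{proof}
The ring $A=\roi[[X_1,\dots,X_5]]$ is a domain of dimension $6$, and we have surjections $A\to R\to\T/J\to\T^{\mathrm{red}}$. By Theorem \ref{dimension} they are all isomorphisms. This proves i).

For ii), put $y_0=p$ and $y_i=X_i$, and let $M_i=M_\gm/(y_0,\dots,y_{i-1})$. Suppose that $y_0,\dots,y_{i-1}$ is a regular sequence on $M_\gm$, where $0\leqslant i\leqslant5$. Then $M_i$ has projective dimension at most $i+1$ over $\Lambda$. If $M_i[y_i]$ were non-zero, it would have $\delta\leqslant5-i$, and so grade at least $i+2$ by Lemma \ref{grade}. This contradicts (\ref{purity}). By induction, $y_0,\dots,y_5$ is regular on $M_\gm$. Thus $\mathrm{Tor}_1^A(M_\gm,\F)=0$, and the non-zero compact $A$-module $M_\gm$ is a product of copies of $A$.

For iii), $\rho$ defines a homomorphism from $A=R$ to the ring of integers $\roi'$ of a finite extension of $E$. By ii), $M'=M_\gm\otimes_A\roi'$ is non-zero and has no $p$-torsion. Since $J$ is nilpotent, $M'/JM'$ is not killed by any power of $p$. Being finitely generated over $\Lambda$, it has a non-zero compact quotient without $p$-torsion, and hence a non-zero continuous $\roi'$-linear functional. This functional is the required eigenvector.
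\end{proof}

\begin{remark}
The hypothesis also holds when $\overline\rho_\gm$ is absolutely irreducible and $H^2(G_{K,S},\mathrm{ad}\,\overline\rho_\gm)=0$, since $H^1(G_{K,S},\mathrm{ad}\,\overline\rho_\gm)$ then has dimension $5$.
\end{remark}

\subsection{Eisenstein families}

Now let $\overline\rho_\gm=\overline\chi_1\oplus\overline\chi_2$, where the two characters have conductor dividing $Np$ and $\overline\chi=\overline\chi_1/\overline\chi_2\neq1$. Let $\Gamma$ be the maximal abelian pro-$p$ quotient of $G_{K,S}$, which has $\Z_p$-rank $2$.

We recall the structure of $R$ from \cite[\S1.4--1.5]{BC} (see \cite[\S3]{WE} for finiteness and continuity). The reducible locus is cut out by an ideal $I$, and $R/I=\roi[[\Gamma\times\Gamma]]$ parametrizes pairs of characters $(\chi_1,\chi_2)$ lifting $(\overline\chi_1,\overline\chi_2)$. This ring is reduced, has no $p$-torsion, and is equidimensional of dimension $5$. Its irreducible components are the Eisenstein families. There are finite $R$-modules $B_+$ and $B_-$ such that $I$ is a quotient of $B_+\otimes_RB_-$ and, for every ideal $\mathfrak a\supset I$,
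\begin{equation}\label{GMA}
\Hom_R(B_\pm,R/\mathfrak a)\hookrightarrow H^1\big(G_{K,S},(\chi_1/\chi_2)^{\pm1}\bmod\mathfrak a\big).
\end{equation}

\begin{theorem}\label{families}
Let $\eta\in\Spec R$ be the generic point of an Eisenstein family. Then $R_\eta\to\T^{\mathrm{red}}_\eta$ is an isomorphism of discrete valuation rings. Hence $\eta$ lies on a unique irreducible component of $\Spec R$, which has dimension $6$ and is contained in $\Spec\T$.
\end{theorem}

\begin{proof}
Characters of $\Gamma$ are tamely ramified outside $p$, so all lifts of $\overline\chi_1$ and $\overline\chi_2$ have conductor dividing $Np^\infty$. By Lemma \ref{eispoints}, $\eta\in\Spec\T$. Since $\dim R/\eta=5$, Theorem \ref{dimension} shows that $\T^{\mathrm{red}}_\eta$ has dimension at least $1$.

Let $\chi=\chi_1/\chi_2$ over $R/\eta$. The formation of $H^2(G_{K,S},\chi^{\pm1})$ commutes with base change, because $G_{K,S}$ has $p$-cohomological dimension at most $2$. Specialize $\chi$ to the cyclotomic deformation of a character of finite order. There $H^2$ is torsion, by the weak Leopoldt theorem for cyclotomic $\Z_p$-extensions \cite[Ch. X, \S3]{NSW}. So $H^2(G_{K,S},\chi^{\pm1})$ is torsion over $R/\eta$, and $H^1(G_{K,S},\chi^{\pm1})$ has rank $1$ by the Euler characteristic formula.

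By (\ref{GMA}) and Nakayama's lemma, $(B_+)_\eta$ and $(B_-)_\eta$ are cyclic, so $I_\eta$ is principal. As $R/I$ is reduced, $I_\eta$ is the maximal ideal of $R_\eta$. A Noetherian local ring with principal maximal ideal that has a quotient of positive dimension is a discrete valuation ring, and is equal to that quotient. The dimension of the component follows because complete local domains are catenary.
\end{proof}

\begin{lemma}\label{regular}
The ideal $\gm$ is regular if and only if
\begin{equation}\label{dims}
\dim H^1(G_{K,S},\F)\leqslant2\qquad\text{and}\qquad\dim H^1(G_{K,S},\overline\chi^{\pm1})\leqslant1 .
\end{equation}
In this case $R$ is a quotient of $\roi[[X_1,\dots,X_5]]$.
\end{lemma}

\begin{proof}
The first assertion is the Euler characteristic formula. Under (\ref{dims}) we have $\Gamma\cong\Z_p^2$, so $R/I$ is a power series ring in four variables. By (\ref{GMA}) for the maximal ideal, $B_+$ and $B_-$ are cyclic, so $I$ is principal.
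\end{proof}

Together with Theorem \ref{RT}, this proves Theorem \ref{C}.

\subsection{Non-cuspidal base change}

Let $\varphi$ be a Hecke character of $K$ of infinity type $(-k-1,0)$ with $k\geqslant0$. Let $\theta_\varphi=\sum a_nq^n$ be the associated newform, of weight $k+2$ and nebentypus $\varepsilon$, and take $N$ divisible by its level. Its base change $\theta_{\varphi/K}$ is a non-cuspidal Bianchi modular form of weight $(k,k)$. For each embedding $\overline\Q\hookrightarrow\overline\Q_p$, the corresponding Galois representation is $\varphi_p\oplus\varphi_p^c$, where $\varphi_p$ is the $p$-adic character attached to $\varphi$ and $c$ is complex conjugation.

\begin{corollary}\label{CM}
There is a constant $p_0$, depending on $\varphi$ and $N$, with the following property. Let $p>p_0$ and fix $\overline\Q\hookrightarrow\overline\Q_p$. If $k=0$, assume that $a_p^2-\varepsilon(p)$ is a $p$-adic unit. Then the ideal $\gm$ attached to $\theta_{\varphi/K}$ is generic and regular. In particular, every continuous $\rho:G_{K,S}\to\GL_2(\overline\Q_p)$ with $\overline\rho^{\mathrm{ss}}=\overline\varphi_p\oplus\overline\varphi_p^c$ occurs in the completed cohomology of tame level $N$.
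\end{corollary}

\begin{proof}
Put $\chi=\varphi_p/\varphi_p^c$ and let $p$ be large. If $p$ splits, the restrictions of $\overline\chi$ to the two inertia groups at $p$ are $\omega^{k+1}$ and $\omega^{-k-1}$. If $p$ is inert, the restriction to inertia is $\omega_2^{\pm(k+1)(p-1)}$, where $\omega_2$ is a fundamental character of level two and $\omega=\omega_2^{p+1}$. In both cases $\overline\chi\neq1$, and $\overline\chi\omega$ and $\overline\chi\omega^{-1}$ have order at least $(p-1)/(k+2)>1$.

A group is not the union of two proper subgroups. So by Chebotarev's theorem there is a split prime $\ell=\gl\overline\gl$ outside $S$ with $\overline\chi(\mathrm{Frob}_\gl)\neq\ell^{\pm1}$. The same holds at $\overline\gl$, since $\chi^c=\chi^{-1}$. Hence $\gm$ is generic.

We claim that $\overline\chi\neq\omega^{\pm1}$ on each decomposition group at $p$. This is visible on inertia unless $k=0$ and $p$ splits. In that case $\overline\chi^{\pm1}$ is locally the product of $\omega$ and an unramified character sending Frobenius to $(a_p^2/\varepsilon(p))^{\pm1}$, which is non-trivial by assumption. By local duality, $H^2(K_v,\overline\chi^{\pm1})=0$ for all $v\mid p$.

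Let $E'$, with ring of integers $\roi'$, contain the values of $\varphi_p$, and put $W=(E'/\roi')(\chi)$. By the claim, $\bigoplus_{v\mid p}H^1(K_v,W)$ is divisible of corank $2$. The Bloch--Kato subgroup has corank $1$, because $\chi$ has Hodge--Tate weights $k+1$ and $-k-1$. The quotient is therefore isomorphic to $E'/\roi'$, and we obtain a map
\begin{equation}\label{loc}
H^1(G_{K,S},W)\longrightarrow E'/\roi' .
\end{equation}

The trace zero adjoint representation of $\theta_\varphi$ has $\mathrm{Ind}_K^\Q\chi$ as a direct summand. By Shapiro's lemma, the kernel of (\ref{loc}) is a summand of the adjoint Selmer group of $\theta_\varphi$ with divisible coefficients, defined by the Bloch--Kato condition at $p$ and no condition at the primes dividing $N$. Diamond, Flach and Guo \cite{DFG} prove that, for all but finitely many primes of the Hecke field, the length of this Selmer group is the valuation of a fixed non-zero ideal, namely the congruence ideal. So (\ref{loc}) is injective for large $p$.

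Since $H^0(G_{K,S},W)=0$, it follows that $\dim H^1(G_{K,S},\overline\chi)\leqslant1$. Conjugating by $c$ gives the same bound for $\overline\chi^{-1}$. Finally, class field theory gives $\Gamma\cong\Z_p^2$ as soon as $p$ divides neither the class number of $K$ nor $|(\roi_K/N)^\times|$. Thus (\ref{dims}) holds, and we conclude by Lemma \ref{regular} and Theorem \ref{RT}.
\end{proof}

\end{document}
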